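# Entropy and escape of mass for all lattices in semisimple Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Einsiedler, Kadyrov and Pohl proved that, for diagonal flows in real rank one, escaping mass carries at most half of the maximal entropy. We prove the corresponding inequality, with the optimal constant, for every lattice in every connected semisimple Lie group with finite centre and for every diagonal flow. The constant is given by an explicit formula in terms of root data.

## 1. Results

Let $G$ be a connected semisimple Lie group with finite centre, $\Gamma$ a nonuniform lattice, and $X=G/\Gamma$. Fix an Iwasawa decomposition $G=KAN$. Let $W$ be the Weyl group of $\mathfrak a=\operatorname{Lie}A$, and let $\rho$ be half the sum of the positive roots, counted with multiplicity.

Every $\mathbb R$-diagonalizable one-parameter subgroup is conjugate to $a_t=\exp(tH)$ with $H$ in the closed positive chamber. Put $a=a_1$. The maximal entropy of $a$ on $X$ is $h_{\max}=2\rho(H)$, and Haar measure attains it [MT]. The *entropy at infinity* is
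$$h_\infty=\sup\{\limsup_n h_{\mu_n}(a):\ \mu_n\ a\text{-invariant probability measures},\ \mu_n\to0\}.$$
Convergence of measures on $X$ is always tested against $C_c(X)$.

### Previous results

- **Real rank one.** Einsiedler, Kadyrov and Pohl [EKP], extending [ELMV], proved inequality (2) below with the constant $h_{\max}/2$. Kadyrov and Pohl [KP] proved that it is sharp. For analogues in variable negative curvature, see [RV, Ve].
- **Hilbert modular spaces.** Kadyrov [Ka1] proved $h_\infty\le h_{\max}/2$, and conjectured the same threshold in $\mathbb Q$-rank one.
- **The lattice $\mathrm{SL}_d(\mathbb Z)$.** For flows with two eigenvalues, the upper bound is due to [EK, KKLM] and its sharpness to [Ka2, Ki]. For arbitrary $H=\operatorname{diag}(t_1,\dots,t_d)$, Mor [M1, M2] proved $h_\infty\le h_{\max}-\sum_i\max(t_i,0)$ and announced that this is sharp. These bounds do not involve the entropy of the limit measure.
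- **General lattices.** The height functions of Eskin and Margulis [EM] give contraction estimates with non-optimal rates; see Guan and Shi [GS].

To my knowledge, no formula for $h_\infty$ was known for general lattices of higher rank.

### The main theorem

We recall the structure of lattices [WM, Chapters 4 and 5]. The quotient of $G$ by its maximal compact normal subgroup is a product $\prod G_i$, where the projections $\Gamma_i$ of $\Gamma$ are irreducible lattices and the map $X\to\prod G_i/\Gamma_i$ is proper. To each nonuniform $\Gamma_i$ we attach linear forms on $\mathfrak a$.

- If $G_i$ has real rank one, we take its simple root.
- Otherwise, by Margulis' arithmeticity theorem, $G_i=\mathbf G(\mathbb R)^\circ$ for an adjoint $\mathbb Q$-simple group $\mathbf G$, and $\Gamma_i\subset\mathbf G(\mathbb Q)$ is arithmetic. After conjugating $\Gamma$, the Lie algebra $\mathfrak s$ of a maximal $\mathbb Q$-split torus lies in $\mathfrak a$, with compatible orderings. We take the fundamental weights of the $\mathbb Q$-root system, extended by zero on $\mathfrak s^\perp$. Orthogonality refers to the Killing form.

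Let $\Omega$ be the set of all these forms, and let $\mathcal C=\operatorname{conv}(WH)$. Define
$$M_\omega=\max\{\rho(Y):Y\in\mathcal C,\ \omega(Y)=0\},\qquad M=\max_{\omega\in\Omega}M_\omega,\qquad h_*=\rho(H)+M.$$
Since $0\in\mathcal C$, we have $h_{\max}/2\le h_*\le h_{\max}$. Put $\sigma(\lambda)=\max_{w\in W}\lambda(wH)$ for $\lambda\in\mathfrak a^*$. Linear programming duality gives
$$M_\omega=\min_{\beta\in\mathbb R}\sigma(\rho-\beta\omega).\tag{1}$$

**Theorem 1.** *Let $G$, $\Gamma$ and $H$ be as above.*

*(i) If $a$-invariant probability measures $\mu_n$ converge to $\nu$, then*
$$\limsup_{n}h_{\mu_n}(a)\le \nu(X)\,h_{\nu/\nu(X)}(a)+(1-\nu(X))\,h_*.\tag{2}$$
*The first term is read as $0$ if $\nu=0$.*

*(ii) For every $a$-invariant measure $\nu$ with $\nu(X)\le1$, some sequence $\mu_n\to\nu$ gives equality in (2). In particular, $h_\infty=h_*$.*

In real rank one $M=0$, and we recover the theorems of [EKP] and [KP].

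**Corollary 2.** *Suppose that $H$ has a nonzero component in each $G_i$ for which $\Gamma_i$ is nonuniform. Then $h_*<h_{\max}$. If $\mu_n\to\nu$ and $\limsup h_{\mu_n}(a)\ge c$, where $c\in[h_*,h_{\max}]$, then*
$$\nu(X)\ge\frac{c-h_*}{h_{\max}-h_*},$$
*and this bound is attained.*

**Corollary 3.**

*(a) Let $\Gamma$ be an irreducible arithmetic lattice of $\mathbb Q$-rank one, and let $\rho^0$ be half the sum of the positive real roots that vanish on $\mathfrak s$. Then $h_\infty=\frac12h_{\max}+\sigma(\rho^0)$. Thus the threshold $\frac12h_{\max}$ conjectured in [Ka1] holds for all $H$ if and only if a minimal $\mathbb Q$-parabolic subgroup is also minimal over $\mathbb R$.*

*(b) Let $\Gamma=\mathrm{SL}_d(\mathcal O_k)$ for a number field $k$. If $H$ has entries $t_{v,1}\ge\dots\ge t_{v,d}$ at the archimedean place $v$, then*
$$h_\infty=h_{\max}-\max_{1\le j<d}\sum_v[k_v:\mathbb R]\,(t_{v,1}+\dots+t_{v,j}).$$

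*(c) Let $\Gamma=\mathrm{Sp}_{2n}(\mathbb Z)$. If $H$ has eigenvalues $\pm t_1,\dots,\pm t_n$ with $t_i\ge0$, then $h_\infty=h_{\max}-\sum_i t_i$.*

For example, take the integral special orthogonal group of $x_1x_2+x_3^2+x_4^2-3x_5^2$. It has $\mathbb Q$-rank one and real rank two. For $H=(t_1,t_2)$ with $t_1\ge t_2\ge0$ and $t_1>0$, part (a) gives $h_{\max}=3t_1+t_2$ and $h_\infty=2t_1+t_2/2>h_{\max}/2$.

### Method

We construct a height function in the spirit of [EMM, EM] whose contraction rate is optimal. Spherical functions compute the rate. The main difficulty is to choose exponents for the different parabolic subgroups compatibly and without loss. This is done by a statement about root systems, Proposition 4. The parameter $\beta$ in (1) plays the role of Mor's auxiliary linear functional [M1].

For sharpness, we use that the maximum defining $M_\omega$ is attained on an edge of $\mathcal C$. This reduces the necessary volume estimate to rank one.

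## 2. A convexity statement for root systems

Let $\Phi$ be an irreducible, possibly nonreduced, root system in a Euclidean space $E$. Let $\Delta$ be a base, $\omega_\alpha$ the fundamental weights, and $W_\Phi$ the Weyl group. Fix positive $W_\Phi$-invariant multiplicities.

For $I\subset\Delta$, let $\delta_I$ be half the sum, with multiplicities, of the positive roots in the span of $I$. Put $\delta=\delta_\Delta$. Then $\delta$ is strictly dominant, and $\delta_I$ is its orthogonal projection to the span of $I$. For $\lambda=\sum\lambda_\alpha\omega_\alpha$, put $\operatorname{supp}\lambda=\{\alpha:\lambda_\alpha\ne0\}$.

Call a finite set $\Lambda$ of nonzero dominant vectors *admissible* if it contains a positive multiple of every $\omega_\alpha$ and, for some $c>0$,
$$\lambda-c\alpha\in\operatorname{conv}(\Lambda\cup\{0\})\qquad(\lambda\in\Lambda,\ \alpha\in\operatorname{supp}\lambda).\tag{3}$$

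**Proposition 4.** *Let $D\subset E$ be a $W_\Phi$-invariant convex set that meets each line $\delta+\mathbb R\omega_\alpha$. Then there is an admissible set $\Lambda$ with $\delta-\Lambda\subset D$.*

*Proof.* We use two kinds of admissible sets.

**First kind.** The set $\Lambda_0=\{\delta-\delta_I:I\subsetneq\Delta\}$ is admissible. To see this, consider
$$\Pi=\{\lambda:\ \langle\lambda,\alpha\rangle\ge0,\ \langle\delta-\lambda,\omega_\alpha\rangle\ge0\ \text{ for all }\alpha\in\Delta\}.$$
It contains $\Lambda_0\cup\{0\}$. It is bounded, since $|\lambda|^2\le\langle\lambda,\delta\rangle$ on $\Pi$.

The two inequalities for a given $\alpha$ cannot both be equalities at a point of $\Pi$. Indeed, if the second is an equality, then $\delta-\lambda$ is a nonnegative combination of the other simple roots, so $\langle\lambda,\alpha\rangle\ge\langle\delta,\alpha\rangle>0$. At a vertex, therefore, exactly one equality holds for each $\alpha$, and the vertex has the form $\delta-\delta_I$. Hence $\Pi=\operatorname{conv}(\Lambda_0\cup\{0\})$. The defining inequalities of $\Pi$ now give (3) for small $c$.

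**Second kind.** Suppose that $\Phi$ is simply laced and that numbers $z_\alpha>0$ satisfy
$$2z_\alpha\ge\sum_{\gamma\sim\alpha}z_\gamma,\tag{4}$$
where $\sim$ denotes adjacency in the Dynkin diagram. Then $\{\omega_\alpha/z_\alpha\}$ is admissible, because
$$\frac{\omega_\alpha}{z_\alpha}-\frac{\alpha}{2z_\alpha}=\sum_{\gamma\sim\alpha}\frac{z_\gamma}{2z_\alpha}\cdot\frac{\omega_\gamma}{z_\gamma}.$$

We also use the standard description of the convex hull of a Weyl orbit, in the following form.

(∗) *If $\lambda\in D$, $\lambda'$ is dominant, and $\lambda-\lambda'$ is a nonnegative combination of simple roots, then $\lambda'\in D$.*

Let $w_I$ be the longest element of the Weyl group of $I$. Put $\iota=-w_\Delta$ and $I_\alpha=\Delta\setminus\{\alpha\}$. The line $\delta+\mathbb R\omega_\alpha$ passes through $\delta_{I_\alpha}$, and
$$w_\Delta w_{I_\alpha}(\delta_{I_\alpha}+s\omega_\alpha)=\delta_{I_{\iota\alpha}}-s\omega_{\iota\alpha}.\tag{5}$$
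By convexity, $\delta_{I_\alpha}\in D$ whenever $\iota\alpha=\alpha$. Also $\delta_J=\frac12(\delta_I+w_Jw_I\delta_I)$ for $J\subset I$. So $\Lambda_0$ works as soon as all $\delta_{I_\alpha}$ lie in $D$.

This settles the case $\iota=1$. The remaining types are $D_n$ with $n\ge5$ odd, $A_{d-1}$ with $d\ge3$, and $E_6$. In these types all multiplicities are equal, so by rescaling we may take them to be $1$. We use Bourbaki's numbering.

**Type $D_n$, $n=2m+1\ge5$.** We have $\delta_{I_k}\in D$ for $k\le n-2$. The dominant conjugate of $\delta_{I_1}$ is $(n-2,n-3,\dots,1,0,0)$. The dominant conjugate of both $\delta_{I_{n-1}}$ and $\delta_{I_n}$ is $(m,m,\dots,1,1,0)$.

The difference of these two vectors has first entry $m-1\ge1$ and last entry $0$. Its only negative entry is a $-1$ in position $n-1$. Its partial sums are therefore nonnegative, and it is a nonnegative combination of simple roots. By (∗), $\delta_{I_{n-1}},\delta_{I_n}\in D$, so $\Lambda_0$ works.

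**Type $A_{d-1}$.** Work in $\mathbb R^d/\mathbb R(1,\dots,1)$, where $-\delta=(1,2,\dots,d)$ and $\omega_k=e_1+\dots+e_k$. Choose $\beta$ with $\delta-\beta\omega_1\in D$. By (5), this vector is conjugate to $\delta-(d-\beta)\omega_{d-1}$. Applying (∗) to one of these two vectors, we may assume $1\le\beta\le d-1$. Put
$$z_k=\min\Big(\frac k\beta,\frac{d-k}{d-\beta}\Big).$$
Exponents of this shape appear in [KKLM]. The sequence is concave with $z_0=z_d=0$, so (4) holds.

Let $k\le\beta$, and put $s=\beta/k\ge1$. The vectors $s\omega_k-\delta$ and $\beta\omega_1-\delta$ agree outside their first $k$ entries. In increasing order, those entries are respectively
$$(1+s,\dots,k+s)\qquad\text{and}\qquad(2,\dots,k,1+\beta).$$
The sums agree, and $j+s\ge j+1$ for $j<k$. So the first list is majorized by the second, and is a convex combination of its permutations. Hence $\delta-\omega_k/z_k\in D$. For $k\ge\beta$, use the mirror argument, starting from $\delta-(d-\beta)\omega_{d-1}$.

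**Type $E_6$.** Here $|\delta|^2=78$ and
$$(\langle\delta,\omega_k\rangle)_k=(8,11,15,21,15,8),\qquad(|\omega_k|^2)_k=(\tfrac43,2,\tfrac{10}3,6,\tfrac{10}3,\tfrac43).$$
Choose $\beta$ with $\delta-\beta\omega_1\in D$. By (5), $\delta-(12-\beta)\omega_6\in D$. Replacing $D$ by $\iota D$ if necessary, we may assume $\beta\le6$.

Square brackets will denote coordinates in the basis $(\omega_k)$. Applying the simple reflections $s_1,s_3,s_4,s_2,s_5$, in this order, to $\delta-\beta\omega_1$ gives
$$\lambda'(\beta)=[1,\ \beta-4,\ 1,\ 5-\beta,\ \beta-4,\ 5-\beta].$$
The vector $\lambda'(5)$ is dominant, and
$$\lambda'(\beta)-\lambda'(5)=\tfrac{5-\beta}3(\alpha_1+2\alpha_3+3\alpha_4+\alpha_5+2\alpha_6).$$
By (∗), we may therefore assume $5\le\beta\le6$. Applying $s_4$ and $s_6$ to $\lambda'(\beta)$ gives
$$\lambda''=[1,\ 1,\ 6-\beta,\ \beta-5,\ 6-\beta,\ \beta-5]\in D.$$
Its coordinates in the basis of simple roots are
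$$(7-\tfrac\beta3,\ 7,\ 13-\tfrac{2\beta}3,\ 13,\ 11-\tfrac\beta3,\ 3+\tfrac\beta3)\ \ge\ (5,7,9,13,9,\tfrac{14}3).$$
Thus $\langle\lambda'',\omega_k\rangle\ge4|\omega_k|$ for all $k$. By (∗) and Weyl invariance, $D$ contains the ball of radius $4$ about the origin. Put
$$z_1=\frac1\beta,\quad z_6=\frac1{12-\beta},\quad z_2=\frac2{11},\quad z_4=\frac4{11},\quad z_3=\frac{z_1+z_4}2,\quad z_5=\frac{z_6+z_4}2.$$
Condition (4) is an equality at the nodes $2,3,5$. At the nodes $1,6$ it follows from $z_1,z_6\ge\frac17$. At the node $4$ it follows from $z_1+z_6\le\frac{12}{35}<\frac4{11}$.

It remains to check that $\delta-\omega_k/z_k\in D$. This is known for $k=1,6$. For $k=2$ the vector is $\delta_{I_2}$, and $\iota\alpha_2=\alpha_2$. For $k=3,5$ we have $1/z_k\in[\frac72,4]$, so
$$|\delta-\omega_k/z_k|^2=\tfrac{21}2+\tfrac{10}3\big(\tfrac92-\tfrac1{z_k}\big)^2<16.$$
Finally, $|\delta-\omega_4/z_4|^2=\frac{63}8<16$. ∎

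## 3. A height function with the optimal rate

Give $\mathfrak g$ and its exterior powers the norms defined by the Killing form and the Cartan involution. Define $\kappa:G\to\mathfrak a$ by $g\in Ke^{\kappa(g)}N$. For real $\lambda\in\mathfrak a^*$, put
$$\varphi_\lambda(g)=\int_Ke^{(\lambda-\rho)(\kappa(gk))}\,dk.$$
We use the following results of Harish-Chandra [Kn, Proposition 7.15]. For some $p\ge0$,
$$\varphi_{w\lambda}=\varphi_\lambda\quad(w\in W),\qquad\varphi_\lambda(a_T)\ll T^pe^{(\sigma(\lambda)-\rho(H))T}\quad(T\ge1).\tag{6}$$

**Proposition 5.** *There are constants $C,L,p$ such that, for every $T\ge1$, some continuous proper function $f:X\to[1,\infty)$ satisfies*
$$f(gx)\le\|\mathrm{Ad}\,g\|^Lf(x)\qquad(g\in G,\ x\in X),\tag{7}$$
$$\int_Kf(a_Tkx)\,dk\le CT^pe^{(M-\rho(H))T}f(x)+C\qquad(x\in X).\tag{8}$$

*Proof.* The polytope $\mathcal C$ is the product of the corresponding polytopes of the factors $G_i$. Hence $M-\rho(H)$ is the maximum of the corresponding quantities over the nonuniform factors. By summing pull-backs, it suffices to treat one such factor. We begin with the arithmetic case.

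**Step 1: the exponents.** Let $\mathbf S$ be the maximal $\mathbb Q$-split torus, and let $\mathbf P_0$ be the standard minimal $\mathbb Q$-parabolic subgroup. We apply Section 2 to the irreducible $\mathbb Q$-root system $\Phi$ in $E=\mathfrak s^*\subset\mathfrak a^*$, with its natural multiplicities.

The centralizer $Z(\mathbf S)$ is an almost direct product of $\mathbf S$ and a connected $\mathbb Q$-anisotropic group. The Lie algebra of the latter acts with trace zero on each $\mathbb Q$-root space, so it is orthogonal to $\mathfrak s$. Thus differentials of $\mathbb Q$-characters of $Z(\mathbf S)$, restricted to $\mathfrak a$, lie in $\mathfrak s^*$. In particular,
$$\rho=\rho^0+\delta,$$
where $\rho^0$ is half the sum of the positive real roots vanishing on $\mathfrak s$.

Maximal $\mathbb R$-split tori of $Z(\mathbf S)$, together with a choice of positive roots, are conjugate under $Z(\mathbf S)(\mathbb R)$. So every element of $W_\Phi$ is induced by an element of $W$ that preserves $\mathfrak s$ and fixes $\rho^0$. Therefore
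$$\lambda\mapsto\sigma(\rho^0+\lambda)\quad\text{is convex and }W_\Phi\text{-invariant on }\mathfrak s^*.\tag{9}$$
By (1), Proposition 4 applies to $D=\{\lambda:\sigma(\rho^0+\lambda)\le M\}$. We obtain an admissible set $\Lambda$ with
$$\sigma(\rho-\lambda)\le M\qquad(\lambda\in\Lambda).\tag{10}$$

**Step 2: reduction theory.** For $\alpha\in\Delta$, let $\mathbf P_\alpha$ be the corresponding standard maximal $\mathbb Q$-parabolic subgroup, with nilradical $\mathfrak n_\alpha$. Let $v_\alpha$ be a rational vector spanning $\bigwedge^{\rm top}\mathfrak n_\alpha$, and rescale the norm so that $\|v_\alpha\|=1$. This vector is fixed by $N$ and has weight $n_\alpha\omega_\alpha$ for some $n_\alpha>0$. For $g\in\mathbf G(\mathbb R)$, define $\xi(g)\in\mathfrak s$ by
$$\omega_\alpha(\xi(g))=-n_\alpha^{-1}\log\|gv_\alpha\|\qquad(\alpha\in\Delta).$$
For $g\in G$ and $\lambda\in\mathfrak s^*$, we have $\lambda(\xi(g))=-\lambda(\kappa(g))$.

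Reduction theory [Bo, 12.2 and 13.1] gives a finite set $F\subset\mathbf G(\mathbb Q)$ and a compact set $\mathcal B\subset\mathbf G(\mathbb R)$ with the following property. For each $g\in G$ there are $q_0\in\Gamma F$ and a dominant $Z\in\mathfrak s$ such that $gq_0\in\mathcal Be^{-Z}$.

Then $\xi(gq_0)=Z+O(1)$. We claim that, for all $q\in\Gamma F$,
$$\omega_\alpha(\xi(gq))\le\omega_\alpha(Z)+O(1)-\begin{cases}0,&qv_\alpha\in\mathbb Rq_0v_\alpha,\\ \alpha(Z)/n_\alpha,&\text{otherwise}.\end{cases}\tag{11}$$
Indeed, the vectors $v=q_0^{-1}qv_\alpha\in F^{-1}\Gamma Fv_\alpha$ have bounded denominators. So their nonzero $\mathbf S$-weight components are bounded below in norm.

By the Poincaré–Birkhoff–Witt theorem, the representation generated by $v_\alpha$ is the sum of $\mathbb Rv_\alpha$ and of weight spaces with weights
$$n_\alpha\omega_\alpha-\sum_{\gamma\in\Delta}k_\gamma\gamma,\qquad k_\gamma\ge0,\quad k_\alpha\ge1.$$
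Since $\|gqv_\alpha\|\gg\|e^{-Z}v\|$ and $Z$ is dominant, (11) follows.

**Step 3: the function.** Let $\tau\in\mathfrak s$ satisfy $\alpha(\tau)=t$ for all $\alpha\in\Delta$, where $t$ will be large in terms of $T$. Define
$$f(g\Gamma)=\sup_{q\in\Gamma F}\ \max_{\lambda\in\Lambda\cup\{0\}}e^{\lambda(\xi(gq)-\tau)},\qquad\Psi=\max_{\lambda\in\Lambda\cup\{0\}}\lambda.$$
By Step 2,
$$\log f(g\Gamma)=\Psi(Z-\tau)+O(1).\tag{12}$$
Here and below, the $O(1)$ terms do not depend on $g$, $t$ or $T$. Since $\Lambda$ contains a positive multiple of each $\omega_\alpha$, the function $f$ is proper.

When $g$ is replaced by $hg$, each term in the definition of $f$ changes by a factor of at most $\|\mathrm{Ad}\,h\|^L$, with $L$ independent of $t$. This gives (7) and continuity.

**Step 4: contraction.** Put $R=2L\log\|\mathrm{Ad}\,a_T\|+1$ and $x=g\Gamma$. Call $(q,\lambda)$ *active* if
$$\lambda(\xi(gq)-\tau)\ge\log f(x)-R.$$
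For $h\in a_TK$, the term of an inactive pair at $hg$ is at most $e^{-1}f(hx)$. So $f(hx)$ is the supremum over active pairs.

Let $(q,\lambda)$ be active, and let $\alpha\in\operatorname{supp}\lambda$. By (11), (12) and (3),
$$\lambda(Z-\tau)\ge\Psi(Z-\tau)-R-O(1)\ge(\lambda-c\alpha)(Z-\tau)-R-O(1).$$
Hence $\alpha(Z)\ge t-(R+O(1))/c$.

On the other hand, if $qv_\alpha\notin\mathbb Rq_0v_\alpha$, then (11) and (12) give $\lambda_\alpha\alpha(Z)/n_\alpha\le R+O(1)$. For large $t$ these two inequalities are incompatible. Fix such a $t$. Then
$$qv_\alpha\in\mathbb Rq_0v_\alpha\quad\text{whenever }(q,\lambda)\text{ is active and }\alpha\in\operatorname{supp}\lambda.$$

Write $gq_0\in k_0\mathbf P_0(\mathbb R)$ with $k_0\in K$. For an active pair and $\alpha\in\operatorname{supp}\lambda$, the vector $gqv_\alpha$ is proportional to $k_0v_\alpha$. Thus $\lambda(\xi(hgq))=\lambda(\xi(gq))-\lambda(\kappa(hk_0))$, and so
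$$f(a_Tkx)\le1+f(x)\sum_{\lambda\in\Lambda}e^{-\lambda(\kappa(a_Tkk_0))}.$$
The integral of the sum over $K$ is $\sum_{\lambda}\varphi_{\rho-\lambda}(a_T)$. Now (6) and (10) give (8).

**Real rank one.** Here $M=0$. Conjugate $\Gamma$ so that $\Gamma\cap N$ is cocompact in $N$, and let $v$ be a unit vector spanning $\bigwedge^{\rm top}\mathfrak n$. The Garland–Raghunathan theorem [GR] (see [EKP, §§2–3]) gives a finite set $F\subset G$ containing $e$, and $\varepsilon_0>0$, such that:

- $d(g\Gamma)=\inf_{q\in\Gamma F}\|gqv\|$ is positive and tends to $0$ at infinity;
- any two vectors of $g\Gamma Fv$ of norm less than $\varepsilon_0$ are proportional.

Take $f=\max(1,e^{-t}d^{-1/2})$, which corresponds to $\Lambda=\{\rho\}$. For large $t$, the vectors $gqv$ of all active pairs $(q,\rho)$ have norm less than $\varepsilon_0$, so they are proportional. The last paragraph of Step 4 then applies unchanged. ∎

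## 4. Proof of Theorem 1(i)

We may assume $H\ne0$. Let $U$ be the expanding horospherical subgroup of $a$, and let
$$Q=\{g:\ a_tga_{-t}\text{ is bounded for }t\ge0\}.$$
Multiplication $Q\times U\to G$ is a diffeomorphism onto an open set, on which Haar measure is a product of Haar measures.

Let $V\subset U$ and $B\subset Q$ be the exponentials of the closed unit balls of their Lie algebras. They are compact symmetric neighbourhoods of $e$, and
$$a_{-t}Va_t\subset V,\qquad a_tBa_{-t}\subset B\qquad(t\ge0).$$

Fix a metric on the one-point compactification $\hat X$, on which $G$ acts continuously. We use Katok's formula [Kat, Theorem 1.1]. For an ergodic measure of a homeomorphism of a compact metric space, and any $\theta\in(0,1)$, the entropy equals
$$\lim_{r\to0}\liminf_n\tfrac1n\log N(n,r,\theta).$$
Here $N(n,r,\theta)$ is the least number of Bowen $(n,r)$-balls that cover a set of measure at least $\theta$.

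Fix $\varepsilon>0$ and a compact set $\mathcal K$ with $\nu(\partial\mathcal K)=0$ and $\nu(X\setminus\mathcal K)<\varepsilon$. Let $T\in\mathbb N$, put $b=a_T$, and take $f$ from Proposition 5. In this section, $C$ and implied constants may depend on $\mathcal K$, but not on $T$.

**Step 1: digits.** Put $V_T=b^{-1}Vb$. Let $\mathcal D\subset V$ be a maximal set such that $d'd^{-1}\notin V_T$ for distinct $d,d'\in\mathcal D$. Then $V\subset V_T\mathcal D$.

Fix a symmetric neighbourhood $V'$ of $e$ in $U$ with $V'^2\subset V$. The sets $b^{-1}V'bd\subset V^2$ are disjoint, and each has measure $\asymp e^{-h_{\max}T}$. Thus $|\mathcal D|\ll e^{h_{\max}T}$, and (7) gives
$$\sum_{d\in\mathcal D}f(bdy)\ll e^{h_{\max}T}\int_{V^2}f(buy)\,du\ll e^{h_{\max}T}\int_{KBV^2}f(bgy)\,dg.$$
The last domain is left $K$-invariant, so (7) and (8) give
$$\sum_{d\in\mathcal D}f(bdy)\ll T^pe^{h_*T}f(y)+e^{h_{\max}T}.$$

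Choose $R\ge1$ with $f\le R$ on $bV^2B\mathcal K$, and put $\phi=f+R$. Then:

- (a) $\sum_d\phi(bdy)\le CT^pe^{h_{\max}T}\phi(y)$ for all $y$;
- (b) $\sum_d\phi(bdy)\le CT^pe^{h_*T}\phi(y)$ if $f(y)\ge Re^{h_{\max}T}$;
- (c) $\phi(bdy)\le2\phi(y)$ if $y\in VB\mathcal K$ and $d\in\mathcal D$.

**Step 2: a partition.** As in [ELMV, EKP], we use a partition with a compact part, an intermediate part and a cusp part. Choose a compact set with $\nu$-null boundary
$$\mathcal K'\supset\mathcal K\cup BV\{f\le Re^{h_{\max}T}\}.$$
Choose a symmetric neighbourhood $O$ of $e$ in $G$, inside a compact set independent of $T$, so small that
$$q'u'\in O^2qu,\quad q,q'\in B,\quad u,u'\in V\quad\Longrightarrow\quad u'\in V_Tu.$$
Let $\eta$ consist of $X\setminus\mathcal K'$, of $\mathcal K'\setminus\mathcal K$, and of a finite partition of $\mathcal K$ into sets $P\subset Ox_P$, with $x_P\in\mathcal K$ and $\nu(\partial P)=0$. This partition has the following property.

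- (d) Given $y\in X$ and an atom $P\subset\mathcal K$, there are at most $C$ digits $d$ such that $quy\in P$ for some $q\in B$ and $u\in V\cap V_Td$.

To prove (d), write $quy=ox_P$ with $o\in O$. The element $g=o^{-1}qu$ lies in a fixed compact set and sends $y$ to $x_P\in\mathcal K$. Since $\Gamma$ is discrete, there are boundedly many such $g$. If two digits $d,d'$ give the same $g$, the choice of $O$ gives $d'\in V_T^3d$. By the disjointness in Step 1, this leaves boundedly many $d'$.

**Step 3: counting.** Define a weight on the atoms of $\eta$ by
$$w(X\setminus\mathcal K')=CT^pe^{h_*T},\qquad w(\mathcal K'\setminus\mathcal K)=CT^pe^{h_{\max}T},\qquad w(P)=2C\quad(P\subset\mathcal K).$$
We claim that every $b$-invariant probability measure $\mu$ on $X$ satisfies
$$h_\mu(b)\le h_\mu(b,\eta)+\sum_{P\in\eta}\mu(P)\log w(P).\tag{13}$$
By ergodic decomposition, we may assume that $\mu$ is ergodic.

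Choose $y_0$ with $\mu(BVy_0)>0$. Write each $x\in BVy_0$ as $x=qu_0y_0$ with $q\in B$ and $u_0\in V$. Recursively choose $d_j\in\mathcal D$ and $u_{j+1}\in V$, and define $y_{j+1}$, so that
$$u_j=b^{-1}u_{j+1}b\,d_j,\qquad y_{j+1}=bd_jy_j.$$
Then $b^jx=(b^jqb^{-j})u_jy_j\in BVy_j$.

Fix a name $(P_0,\dots,P_{n-1})\in\eta^n$. Let $S_j$ be the set of strings $(d_0,\dots,d_{j-1})$ that arise from points $x$ with $b^ix\in P_i$ for all $i<n$. Each such string determines $y_j$. According to the type of $P_j$, apply (b), or (a), or (c) together with (d). In each case,
$$\sum_{S_{j+1}}\phi(y_{j+1})\le w(P_j)\sum_{S_j}\phi(y_j).$$
Hence $|S_n|\le\phi(y_0)\prod_{j<n}w(P_j)$.

For points with a given string of length $n$, we have
$$b^jx=(b^jqb^{-j})(b^{j-n}u_nb^{n-j})\,b^{j-n}y_n\qquad(0\le j\le n).$$
The two bracketed factors are bounded and depend equicontinuously on $(q,u_n)\in B\times V$, uniformly in $j$ and $n$. So these points are covered by a number of Bowen $(n,r)$-balls that is bounded independently of $n$ and of the string.

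Let $\varepsilon'>0$. By the Shannon–McMillan–Breiman and Birkhoff theorems, for large $n$ at least half of the mass of $BVy_0$ is covered by at most $e^{n(h_\mu(b,\eta)+\varepsilon')}$ names, each satisfying
$$\frac1n\sum_{j<n}\log w(P_j)\le\sum_P\mu(P)\log w(P)+\varepsilon'.$$
Katok's formula now gives (13).

**Step 4: the limit.** On $\hat X$, the measures $\mu_n$ converge to the probability measure $\hat\nu$ obtained from $\nu$ by placing the missing mass at $\infty$. Add $\infty$ to the atom $X\setminus\mathcal K'$. All atoms then have $\hat\nu$-null boundary, so
$$\limsup_nh_{\mu_n}(b,\eta)\le h_{\hat\nu}(b,\eta)\le T\,\nu(X)\,h_{\nu/\nu(X)}(a).$$
Apply (13) to $\mu_n$ and divide by $T$. This gives
$$\limsup_nh_{\mu_n}(a)\le\nu(X)h_{\nu/\nu(X)}(a)+(1-\nu(X))h_*+\varepsilon h_{\max}+\frac{\log(2CT^p)}T.$$
Let $T\to\infty$, and then $\varepsilon\to0$. ∎

## 5. Proof of Theorem 1(ii)

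It suffices to find invariant probability measures $\mu_n\to0$ with $\liminf h_{\mu_n}(a)\ge h_*$. Since entropy is affine, part (i) then shows that the measures $\nu+(1-\nu(X))\mu_n$ give equality in (2).

It also suffices to treat a factor $G_i/\Gamma_i$ whose forms realize $M$. Indeed, we can take the product of the resulting measures with Haar measure on the other factors, and lift to $X$. Invariant lifts exist because the factor map is proper and onto. They have at least the same entropy and still tend to $0$.

So assume that $X$ is such a factor. If $H=0$, point masses suffice. Otherwise, $a$ is mixing for the Haar measure $m_X$, by the Howe–Moore theorem.

Choose $\omega\in\Omega$ with $M_\omega=M$. Choose an extreme point $Y$ of $\mathcal C\cap\ker\omega$ with $\rho(Y)=M$. Since $\ker\omega$ is a hyperplane, $Y$ lies on a closed edge of $\mathcal C$.

**Lemma 6.** *If $Y$ lies on a closed edge of $\mathcal C$, then there is $c>0$ such that*
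$$m_K\{k:\ |\kappa(a_Tk)-TY|\le c\}\gg e^{(\rho(Y)-\rho(H))T}\qquad(T\ge1).$$

*Proof.* Let $\zeta_T$ be the image of the measure $e^{-\rho(\kappa(a_Tk))}dk$ under $k\mapsto\kappa(a_Tk)$. Its Laplace transform is $\lambda\mapsto\varphi_\lambda(a_T)$. So $\zeta_T$ is $W$-invariant, by (6).

The assertion is equivalent to saying that a ball of fixed radius about $TY$ has $\zeta_T$-measure $\gg e^{-\rho(H)T}$. We may therefore replace $Y$ by a $W$-conjugate. Every edge of $\mathcal C$ is conjugate to $[H,s_\gamma H]$ for a simple real root $\gamma$. So assume
$$Y=H-\theta\gamma^\vee,\qquad0\le\theta\le\gamma(H).$$

Let $N_{\pm\gamma}=\exp(\mathfrak g_{\pm\gamma}+\mathfrak g_{\pm2\gamma})$, and let $\bar N^\gamma$ be the group corresponding to the other negative roots. Put $P_{\min}=Z_K(A)AN$, and let $s\in K$ represent $s_\gamma$. The map
$$\bar N^\gamma\times N_\gamma\to G/P_{\min},\qquad(\bar n,n)\mapsto\bar nnsP_{\min},$$
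is a chart onto a translate of the open Bruhat cell. On compact subsets of the chart, the $K$-invariant measure is comparable to the product of Haar measures.

Let $\bar n$ and $n_0$ range over fixed compact sets of positive measure in $\bar N^\gamma$ and $N_\gamma\setminus\{e\}$ respectively. The rank-one Bruhat decomposition gives $n_0s=\bar n_0p_0$, with $\bar n_0\in N_{-\gamma}$ and $p_0\in P_{\min}$ bounded.

Put $Z=\frac12T\theta\gamma^\vee$ and $g=\bar n\,(e^{-Z}n_0e^Z)\,s$. These elements $g$ are bounded, uniformly in $T$. Their images in $G/P_{\min}$ form a set of measure
$$\asymp e^{-2\rho(Z)}=e^{(\rho(Y)-\rho(H))T}.$$
Moreover,
$$a_Tg=(a_T\bar na_{-T})\,(e^{TH-Z}\bar n_0e^{Z-TH})\;e^{TH-Z}p_0e^{-Z}.$$
The two bracketed factors are bounded, because $H$ is dominant and $\gamma(TH-Z)\ge0$. Left multiplication by a bounded element changes $\kappa$ by $O(1)$, and $\kappa$ is a homomorphism on $P_{\min}$. Thus
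$$\kappa(a_Tg)=TH-2Z+O(1)=TY+O(1).$$
If $kP_{\min}=gP_{\min}$, then $\kappa(a_Tk)=\kappa(a_Tg)-\kappa(g)=TY+O(1)$, as required. ∎

Let $v$ be the vector attached to $\omega$ in Section 3, and put
$$X_\varepsilon=\{g\Gamma:\ g\in G,\ \|gv\|\le\varepsilon\}.$$
Since $\inf_{\gamma\in\Gamma}\|\gamma v\|>0$, the set $X_\varepsilon$ misses any given compact set when $\varepsilon$ is small.

**Lemma 7.** *For each $\varepsilon>0$ there are a compact set $\mathcal K\subset X$ and compact sets $E_T\subset\mathcal K\cap a_{-T}\mathcal K$, for $T\ge1$, such that*
$$m_X(E_T)\gg_\varepsilon e^{(M-\rho(H))T},\qquad a_tE_T\subset X_\varepsilon\quad(0\le t\le T).$$

*Proof.* Let $J$ be the stabilizer of $v$ in $G$. Then $\Gamma_J=\Gamma\cap J$ is a lattice in $J$. In real rank one, this holds because $J/N$ is compact. In the arithmetic case, the algebraic stabilizer of $v$ is the kernel of a nontrivial $\mathbb Q$-character of a maximal $\mathbb Q$-parabolic subgroup. Its identity component has no nontrivial $\mathbb Q$-characters, so the Borel–Harish-Chandra theorem [BHC] applies.

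Hence $G/J\cong Gv=\mathbb R_{>0}Kv$ carries a $G$-invariant measure. This measure is smooth and $K$-invariant. It is therefore the image of $\psi(r)\,dk\,dr$ under $(k,r)\mapsto e^rkv$, for a positive continuous function $\psi$.

Since $\omega(Y)=0$, the elements $k$ in Lemma 6 satisfy $\big|\log\|a_Tkv\|\big|\le c'$, with $c'$ independent of $T$. So the shell
$$\mathcal O=\{y\in Gv:\ \varepsilon e^{-2c'-1}\le\|y\|\le\varepsilon\}$$
satisfies $\operatorname{vol}(\mathcal O\cap a_{-T}\mathcal O)\gg_\varepsilon e^{(M-\rho(H))T}$.

The fibres of $G/\Gamma_J\to G/J$ carry natural probability measures, which form a $G$-equivariant family. Choose a compact set $\mathcal J\subset J/\Gamma_J$ of measure at least $\frac34$, and a compact set $\mathcal B\subset G$ with $\mathcal Bv=\mathcal O$. Put $\tilde{\mathcal K}=\mathcal B\mathcal J$. This set fills at least $\frac34$ of each fibre over $\mathcal O$. Thus $\tilde E_T=\tilde{\mathcal K}\cap a_{-T}\tilde{\mathcal K}$ fills at least half of each fibre over $\mathcal O\cap a_{-T}\mathcal O$.

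Let $\mathcal K$ and $E_T$ be the images of $\tilde{\mathcal K}$ and $\tilde E_T$ in $X$. The covering map $G/\Gamma_J\to X$ has bounded multiplicity on $\tilde{\mathcal K}$, which gives the measure estimate.

Finally, $t\mapsto\|a_ty\|^2$ is a sum of exponentials with nonnegative coefficients, so it is convex. For $y\in\mathcal O\cap a_{-T}\mathcal O$, it is at most $\varepsilon^2$ at $t=0$ and at $t=T$, and hence on $[0,T]$. ∎

We now concatenate these excursions. Fix $\varepsilon$ and put $\mathcal K_1=B^2\mathcal K$. In Steps 1 and 2, constants may depend on $\varepsilon$, but not on $T$.

**Step 1: connecting orbits.** Cover $\mathcal K$ by finitely many sets $BVx_i$. For each $T$ there is an index $i$ such that
$$\mathcal A_T=\{u\in V:\ ux_i\in BE_T\}$$
has $m_U(\mathcal A_T)\gg m_X(E_T)$. This holds because $E_T\cap BVx_i\subset B\mathcal A_Tx_i$.

Choose a neighbourhood $O$ of $e$ in $G$ so small that the following holds. For $g\in O$ and $u\in V$, we can write $ug^{-1}=q^{-1}u'$ with $q\in B$ and $u'\in V^2$, and the injective map $u\mapsto u'$ has Jacobian at least $\frac12$.

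There is $S\in\mathbb N$ such that, for every $y\in\mathcal K_1$ and every $i$, some $u_*\in V$ satisfies $a_Su_*y\in Ox_i$. To see this, choose $B_0$ like $B$ but with small radius, and a neighbourhood $O_0$ of $e$ with $B_0O_0\subset O$. By compactness, each set $B_0Vy$ with $y\in\mathcal K_1$ contains one of finitely many nonempty open sets. By mixing, for large $S$ every $a_SB_0Vy$ meets every $O_0x_i$. Since $a_SB_0a_{-S}\subset B_0$, the assertion follows.

**Step 2: one excursion.** Let $T\in\mathbb N$, and now put $b=a_{S+T}$. Given $y\in\mathcal K_1$, write $a_Su_*y=gx_i$ with $g\in O$. For $u\in\mathcal A_T$, put $d=a_{-S}u'a_Su_*\in V^3$. Then
$$a_Sdy=u'gx_i=qux_i\in B^2E_T.$$
It follows that
$$bdy\in\mathcal K_1,\qquad a_tdy\in B^2X_\varepsilon\quad(S\le t\le S+T).\tag{14}$$
These elements $d$ form a set of measure $\gg e^{(M-\rho(H))T}$. Choose a maximal subset $\mathcal D(y)$ of them such that $bd'd^{-1}b^{-1}\notin V^9$ for distinct $d,d'$. Comparing volumes gives
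$$|\mathcal D(y)|\ge c_0e^{h_*T},$$
with $c_0>0$ independent of $y$ and $T$.

**Step 3: many excursions.** Take $T$ so large that $b^{-1}V^4b\subset V$, and fix $y_0\in\mathcal K_1$. Consider all words $(d_0,\dots,d_{n-1})$ with
$$d_j\in\mathcal D(y_j),\qquad y_{j+1}=bd_jy_j.$$
There are at least $(c_0e^{h_*T})^n$ of them. For each word, put
$$u_n=e,\qquad u_j=b^{-1}u_{j+1}b\,d_j\in V^4,\qquad z=u_0y_0.$$
Then $b^jz=u_jy_j$, and
$$a_tb^jz\in V^4a_td_jy_j\qquad(0\le t\le S+T,\ 0\le j<n).$$
These orbit segments stay in a compact set independent of $n$. By (14), they lie in $V^4B^2X_\varepsilon$ during the last $T$ units of each period of length $S+T$.

Suppose that two words first differ at the index $j$, and put $w=u_0'u_0^{-1}\in U$. Then $z'=wz$ and
$$b^{j+1}wb^{-j-1}=u'_{j+1}\,(bd_j'd_j^{-1}b^{-1})\,u_{j+1}^{-1}\notin V.$$
Fix $r\in(0,1)$ such that $r\|\mathrm{Ad}\,a\|$ is smaller than the injectivity radius on that compact set. By the pigeonhole principle, we can retain a proportion of the words, independent of $n$, such that $\|\log w\|<r$ for every retained pair.

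For each such pair, there is a first integer time $t\le n(S+T)$ at which $\|\mathrm{Ad}(a_t)\log w\|\ge r$. At that time, this norm is at most $r\|\mathrm{Ad}\,a\|$. Hence the retained points $z$ form an $(n(S+T)+1,r')$-separated set for $a$, with $r'>0$ independent of $n$.

Average the counting measures along these orbit segments, and take a weak* limit $\mu$ as $n\to\infty$. It is an $a$-invariant probability measure on $X$. By Misiurewicz's argument [Wa, proof of Theorem 8.6], its entropy is at least the exponential growth rate of the separated sets:
$$h_\mu(a)\ge\frac{h_*T+\log c_0}{S+T}.$$
Also, $\mu$ gives mass at most $S/(S+T)$ to any open set disjoint from $V^4B^2X_\varepsilon$.

The compact set $V^4B^2$ does not depend on $\varepsilon$. Taking $\varepsilon\to0$, with $T$ sufficiently large in terms of $\varepsilon$, gives the required sequence. ∎

## 6. Proofs of the corollaries

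*Proof of Corollary 2.* The form $\rho$ attains its maximum on $\mathcal C$ only at $H$. Each $\omega\in\Omega$ is a positive multiple of the sum of the roots in the nilradical of a parabolic subgroup of some $G_i$. This parabolic subgroup is proper in every simple factor of $G_i$; in the arithmetic case this holds because $\mathbf G$ is $\mathbb Q$-simple.

Thus $\omega$ is dominant and nonzero on each of those simple factors. It is therefore a combination, with strictly positive coefficients, of the simple real roots of $G_i$. So $\omega(H)>0$, and hence $M<\rho(H)$.

The mass bound follows from (2). It is attained by Theorem 1(ii), applied to a multiple of Haar measure. ∎

*Proof of Corollary 3.* (a) By (9), the function $s\mapsto\sigma(\rho^0+s\omega)$ is convex and even. So (1) gives $M=\sigma(\rho^0)$. This vanishes for all $H$ exactly when $\rho^0=0$, that is, when no real root vanishes on $\mathfrak s$.

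(b) Here $\rho=\delta$, and all multiplicities equal $m=[k:\mathbb Q]$. The type $A$ argument in Proposition 4 used only the line $\delta+\mathbb R\omega_1$. Applied to $D=\{\lambda\in\mathfrak s^*:\sigma(\lambda)\le M_{\omega_1}\}$, it gives
$$M=M_{\omega_1}=\min_{1\le\beta\le d-1}\sigma(\delta-m\beta\omega_1).$$
The dominant conjugate of $\delta-m\beta\omega_1$ equals $\delta-m\omega_j$ when $\beta=j$ is an integer, and is affine in $\beta$ between consecutive integers. Hence $M=\rho(H)-\max_jm\,\omega_j(H)$. Finally, the orthogonal projection of $H=(H_v)$ to $\mathfrak s$ is $\frac1m\sum_v[k_v:\mathbb R]H_v$.

(c) Order the entries so that $t_1\ge\dots\ge t_n$. We have $\rho=(n,\dots,1)$. By (1), (5) and (9),
$$M_{\omega_k}=\sigma(\delta_{I_k}),\qquad\delta_{I_k}=\big(\tfrac{k-1}2,\dots,-\tfrac{k-1}2,\ n-k,\dots,1\big).$$
For $k=1$, this gives $M_{\omega_1}=\sum_j(n-j)t_j=\rho(H)-\sum_jt_j$.

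For $k\ge2$, order the absolute values of the entries of $\delta_{I_k}$ increasingly. The first is at most $\frac12$, the $i$-th is at most $i-1$ for $i\ge2$, and the last is at most $n-\frac32$. Thus $M_{\omega_k}\le M_{\omega_1}-\frac12(t_1-t_n)\le M_{\omega_1}$. ∎
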